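# Low-lying zeros of cusp forms of prime level beyond the support (−2, 2)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-level density of Maass or holomorphic newforms of a single prime level $N$. The Katz–Sarnak prediction was not known beyond the support $(-2,2)$, even under the Riemann hypothesis for all automorphic $L$-functions. Using the recently announced Riemann hypothesis for Dirichlet $L$-functions, we show that any zero-free half-plane $\Re s>\Theta$ for $\mathrm{GL}(2)$, with $\Theta<1$, gives the support $10/(3+2\Theta)>2$ for all primes $N$ outside a power-saving exceptional set. Under GRH the support is $(-5/2,5/2)$. With no $\mathrm{GL}(2)$ hypothesis, we obtain $[-2,2]$ for every prime level.

## 1. Introduction

Let $N$ be prime. We consider the two weighted families of [CDFMS], both with trivial nebentypus.

- **(M)** Hecke–Maass newforms of level $N$, with $\omega_f=\mathfrak h(t_f)/(\|f\|^2\cosh \pi t_f)$. The fixed function $\mathfrak h\not\equiv0$ is even and nonnegative on $\mathbb R$. It is holomorphic and $O((1+|s|)^{-2-\delta_0})$ in a strip $|\Im s|\le A$, where $A>13$ and $\delta_0>0$.
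- **(H)** Holomorphic newforms of level $N$ and fixed even weight $k$, with the Petersson weights $\omega_f$.

Let $\phi$ be an even Schwartz function with $\widehat\phi$ compactly supported. Write the nontrivial zeros of $L(s,f)$ as $\frac12+i\gamma_f$, and put
$$\mathcal D_N(\phi)=\frac1{\Omega_N}\sum_f\omega_f\sum_{\gamma_f}\phi\Big(\gamma_f\frac{\log N}{2\pi}\Big),\qquad \Omega_N=\sum_f\omega_f .$$
Katz and Sarnak predict that $\mathcal D_N(\phi)\to\widehat\phi(0)+\frac12\phi(0)$.

### Previous results

The prediction is known for $\operatorname{supp}\widehat\phi\subset(-\sigma,\sigma)$ in the following cases.

- Iwaniec, Luo and Sarnak [ILS] obtained $\sigma=3/2$ for (H), and $\sigma=2$ under GRH. Alpoge et al. [AAILMZ] obtained $\sigma=3/2$ for (M).
- Improving on [DFS], Čech, Devin, Fiorilli, Matomäki and Södergren [CDFMS] obtained $\sigma=15/8$ for (M) and $\sigma=2-1/(5k-2)$ for (H). They obtained $\sigma=2$ under the Grand Density Conjecture.
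- In November 2026, Alpöge announced a Lean-verified proof, developed with Claude, of the statement (D) below. Liu [Liu] gives a written proof, following Sernau's shorter version.

> **(D)** No Dirichlet $L$-function vanishes in $\Re s>1/2$.

By [CDFMS, Theorem 1.3] and [DFS, Remark 4.2], (D) gives $\sigma=2$ for both families. To my knowledge this is the record, even if GRH is assumed for all automorphic $L$-functions.

Larger supports are known under GRH for the much bigger family formed by all levels $q\asymp Q$. Baluyot, Chandee and Li [BCL] reach $\sigma=4$. Chandee, Li and Milinovich [CLM] reach $\sigma=3$ for squarefree levels, split by sign. These results use cancellation in a smooth sum over the level. They give no asymptotic for individual levels, and none for an average over prime levels.

### New results

We use (D) as a black box. For $\frac12\le\Theta<1$, consider the following hypothesis.

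> **Z(Θ)** No $L$-function of a cuspidal newform on $\mathrm{GL}(2)/\mathbb Q$ (holomorphic or Maass, of any level and nebentypus) vanishes in $\Re s>\Theta$.

**Theorem 1.** *Assume (D) and Z(Θ), and let*
$$\operatorname{supp}\widehat\phi\subset\Big(-\frac{10}{3+2\Theta},\ \frac{10}{3+2\Theta}\Big).$$
*For either family there is $\delta>0$ such that*
$$\mathcal D_N(\phi)=\widehat\phi(0)+\tfrac12\phi(0)+O(1/\log N)\tag{1}$$
*for all but $O(Q^{1-\delta})$ primes $N\le Q$. The support exceeds $(-2,2)$ for every $\Theta<1$, and under GRH it is $(-\frac52,\frac52)$.*

**Corollary 2.** *Assume (D) and Z(1/2), and let $\varepsilon>0$. For all but $O(Q^{1-\delta(\varepsilon)})$ primes $N\le Q$, the weighted average of $\operatorname{ord}_{s=1/2}L(s,f)$ over (H) is at most $\frac9{10}+\varepsilon$. For the same primes, a weighted proportion at least $\frac35-\varepsilon$ of the forms with root number $+1$ have $L(\frac12,f)\neq0$.*

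The corresponding constants from support $2$ in [ILS] are $1$ and $9/16$. The latter becomes $0.5678\ldots$ with the optimal test function.

Theorem 1 needs the open hypothesis Z(Θ) and allows exceptional levels. I have not been able to remove either restriction. Without them I can add only the endpoint, which is much easier.

**Theorem 3.** *Assume only (D). If $\operatorname{supp}\widehat\phi\subset[-2,2]$, then (1) holds for all large primes $N$, in both families.*

The main work is a bound for Kloosterman sums over primes, with absolute values on each modulus. We write $c\sim C$ for $C<c\le2C$.

**Theorem 4.** *Assume (D) and Z(Θ), and put $\eta=(1-\Theta)/5$. Let $V\in C_c^\infty(0,\infty)$, $t\in\mathbb R$ and $X^{2/5}\ll C\ll X^6$. Set $R=1+C/\sqrt X$ and $T=1+\sqrt X/C$. Then*
$$\sum_{c\sim C}\frac1c\Big|\sum_n\Lambda(n)n^{it}V\Big(\frac nX\Big)S(n,1;c)\Big|\ll_{V,\varepsilon} X^{1-\eta+\varepsilon}R\,\Big(1+\frac{|t|}T\Big)^{3/2}.$$

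In the critical range $C\asymp\sqrt X$, both the large sieve and a direct use of (D) give only $\eta=0$. This is the barrier at support $2$.

The proof uses a variant of Vaughan's identity. In the bilinear terms, Poisson summation replaces the two moduli by one small modulus, which we treat spectrally. The resulting sums have Möbius coefficients, so Z(Θ) applies.

Dispersion was used to pass support $2$ for Dirichlet $L$-functions by Drappeau, Pratt and Radziwiłł [DPR]. Similar exchanges of moduli occur in Venkatesh's work on beyond endoscopy and in the large sieve of Iwaniec and Li. Using Poincaré series on $\mathrm{SL}_2(\mathbb R)$ in place of Bessel transforms is in the spirit of work of Grimmelt and Merikoski.

## 2. Conventions and standard tools

In Sections 2–6 we assume (D) and Z(Θ). The parameter $X$ is large, and all lengths, moduli and twisting frequencies are $X^{O(1)}$. We write $A\preccurlyeq B$ for $A\ll_\varepsilon X^\varepsilon B$, and $\langle t\rangle=1+|t|$. *Negligible* means $O(X^{-A})$ for every $A$.

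A *bump* is a smooth function, supported in a fixed compact subset of its open domain, each of whose derivatives is $\preccurlyeq1$. The domain is $(0,\infty)$ unless we say otherwise. To *separate variables* in a smooth non-oscillating factor is to apply Mellin or Fourier inversion to it. This costs a factor $\preccurlyeq1$, and frequencies larger than $X^\varepsilon$ are negligible.

**Large sieve.** Let $|w(c)|\le1$ and $S,Z\ge1$. Gallagher's lemma [Ga, Theorem 1] and the additive large sieve give
$$\int_{-Z}^Z\sum_{q\le S}\ \sideset{}{^*}\sum_{u\bmod q}\Big|\sum_{c\le C}w(c)c^{iv}e(uc/q)\Big|^2dv\ll(S^2Z+C)C.\tag{2}$$
The same bound holds with primitive characters $\chi \bmod q$ in place of the additive characters.

**Kloosterman sums.** For $\chi \bmod q$ and $q\mid c$, let $S_\chi(m,n;c)=\sum^*_{d\bmod c}\bar\chi(d)e((m\bar d+nd)/c)$. By [KL, §9],
$$S_\chi(m,n;c)\ll c^{\varepsilon}(m,n,c)^{1/2}(cq)^{1/2},\qquad |S_\chi(m,n;p)|\le2\sqrt p\quad(p\nmid mn).\tag{3}$$
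Möbius inversion of Selberg's identity gives
$$\frac{S(ml,1;c)}{c}=\sum_{d\mid(m,l,c)}\mu(d)\,\frac{S(m/d,l/d;c/d)}{c/d}.\tag{4}$$

For a cusp form or Eisenstein series $F$, let $\nu_F$ be one plus the absolute value of its Casimir eigenvalue. We do not restrict the size of $\nu_F$.

**Lemma 5.**

(a) *For every Dirichlet character $\chi$ we have $\sum_{n\le y}\mu(n)\chi(n)n^{iv}\preccurlyeq y^{1/2}$. If $\chi$ is nonprincipal, then also $\sum_{n\le y}\chi(n)n^{iv}\preccurlyeq y^{1/2}$.*

(b) *Let $\lambda_F(n)$ be the Hecke eigenvalues of a cuspidal newform of level dividing $j$. Alternatively, let $\lambda_F(n)=\sum_{ab=n}\chi_1(a)\chi_2(b)(a/b)^{ir}$, with $\chi_1,\chi_2$ characters modulo $j$ and $r\in\mathbb R$. Then*
$$\sum_{n\le y,\ (n,j)=1}\mu(n)\lambda_F(n)n^{iv}\preccurlyeq\nu_F^{\varepsilon}y^\Theta .$$

(c) *For a cuspidal eigenform $F$ of level one, $\sum_{n\le y}\Lambda(n)\lambda_F(n)\ll\nu_F^\varepsilon y^{\Theta+\varepsilon}$.*

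*Proof.* At a fixed distance inside a zero-free half-plane, and away from their poles, $L$, $1/L$ and $L'/L$ are bounded by any fixed positive power of the analytic conductor. This is Littlewood's argument [Ti, Theorem 14.2]. It needs only polynomial growth and boundedness of $\log L$ on $\Re s\ge2$. Part (a) now follows from Perron's formula.

By the Kim–Sarnak bound, the Euler factors $L_p(s,F)$ are uniformly bounded on $\Re s\ge\frac12$. If $\chi$ is the nebentypus, the Dirichlet series in (b) and (c) are
$$\frac{1}{L(s,F)}\prod_{p\mid j}L_p(s,F)\prod_{p\nmid j}\Big(1-\frac{\chi(p)L_p(s,F)}{p^{2s}}\Big),\qquad -\frac{L'}{L}(s,F)+\sum_p\frac{L_p(s,F)\log p}{p^{2s}}.$$
The products and the last sum converge absolutely for $\Re s>\frac12$, so Perron's formula applies again. ∎

**The basic sums.** Let $|w(c)|\le1$ be supported on $c\sim C$. Let $a_m\preccurlyeq1$ be supported on $m\asymp M$, and let $b_l$ be supported on $l\asymp L$, where $C,M,L\gg1$. Put
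$$\mathcal B=\sum_c\frac{w(c)}c\sum_{m,l}a_mb_lS(ml,1;c),\qquad \mathcal B'=\sum_c\frac{w(c)}c\sum_{m,l}a_mb_lS(m,l;c).$$
By (4), $\mathcal B=\sum_d\mu(d)\mathcal B'_d$. Here $\mathcal B_d'$ has coefficients $w(dc),a_{dm},b_{dl}$ and lengths $C/d,M/d,L/d$.

This substitution preserves the hypotheses of Propositions 6 and 8(a), up to a scalar factor of modulus at most one. It divides every term of their bounds by at least $d$. It therefore suffices to prove those bounds for $\mathcal B'$.

## 3. Sums with a smooth variable

**Proposition 6.** *Let $b_l=l^{it}U(l/L)$, with $U$ a bump, and let $K\ge1$. Suppose that for all $g\in\mathbb N$, $v\in\mathbb R$ and $\chi$,*
$$\sum_m a_{gm}\chi(m)m^{iv}\preccurlyeq\begin{cases}(M/g)^{1/2}&\chi\text{ nonprincipal},\\ (KM/g)^{1/2}&\chi\text{ principal}.\end{cases}\tag{5}$$
*Then*
$$\mathcal B\preccurlyeq\langle t\rangle^{3/2}C\sqrt{M/L}+\langle t\rangle M+\sqrt{\langle t\rangle KCML}+\sqrt K\,ML/C .$$

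*Proof.* Put $f(x)=x^{it}U(x/L)$. Poisson summation gives
$$\sum_lf(l)S(m,l;c)=\sum_{(h,c)=1}e(-m\bar h/c)\,\widehat f(h/c).$$
The term $h=0$ occurs only for $c=1$, and contributes $\preccurlyeq ML/C$. Terms with $|h|>X^\varepsilon\langle t\rangle C/L$ are negligible. The two signs of $h$ are treated alike, so we take $h\sim H\preccurlyeq\langle t\rangle C/L$. By reciprocity,
$$e(-m\bar h/c)=e(m\bar c/h)\,e(-m/(hc)).$$

We now separate variables in the two archimedean factors. Let $U_1$ be a bump equal to $1$ on a sufficiently large fixed interval.

First put $\xi_0=H/C$ and $G(\xi)=\widehat f(\xi)U_1(\xi/\xi_0)=\int\rho_1(s)\xi^{is}ds$. The trivial bound and Plancherel's theorem give, for the norms in $L^2(d\xi/\xi)$,
$$\|G\|\preccurlyeq L(1+L\xi_0)^{-1/2},\qquad\|\xi G'\|\preccurlyeq L(1+L\xi_0)^{1/2}.$$
Hence $\|\rho_1\|_1\ll\|G\|^{1/2}\|\xi G'\|^{1/2}\preccurlyeq L$.

Next put $x_0=M/(HC)$, $Z=1+x_0$ and $e(-x)U_1(x/x_0)=\int\rho_2(v)x^{iv}dv$. Then $\|\rho_2\|_2\ll1$, and the range $|v|>X^\varepsilon Z$ is negligible.

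So, for some $|w'(c)|\le1$, the contribution of $h\sim H$ is
$$\preccurlyeq\frac LC\int_{|v|\le X^\varepsilon Z}|\rho_2(v)|\sum_{h\sim H}\Big|\sum_{\substack{c\sim C\\(c,h)=1}}w'(c)c^{-iv}\sum_ma_mm^{iv}e\Big(\frac{m\bar c}h\Big)\Big|\,dv .$$

Write $g=(m,h)$, $m=gm'$ and $h=gh'$, and use
$$\mathbf 1_{(m',h')=1}\,e(m'\bar c/h')=\frac1{\varphi(h')}\sum_{\chi\bmod h'}\tau(\bar\chi)\chi(m')\bar\chi(c).$$
If $\chi$ has conductor $r$, write $h'=rj$. Then $r\sim r_0:=H/(gj)$ and
$$|\tau(\bar\chi)|/\varphi(h')\preccurlyeq 1/(j\sqrt{r_0}).$$
We bound the sum over $m'$ by (5).

For fixed $g$ and $j$, the sum over $c$ is a primitive character sum with coefficients $w'(c)\mathbf 1_{(c,gj)=1}$. Integrate its absolute value against $|\rho_2|$ and sum over $r$ and the primitive characters. By Cauchy–Schwarz and (2), the result is $\preccurlyeq r_0\big((H^2Z+C)C\big)^{1/2}$. The term $r=1$ alone, which forces $r_0\asymp1$, is $\preccurlyeq r_0\big((Z+C)C\big)^{1/2}$.

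Since $\sum_{g,j}\sqrt{r_0}/(j\sqrt g)\preccurlyeq\sqrt H$, the total is
$$\preccurlyeq L\sqrt{\frac{HM}C}\,\big(H^2Z+KZ+KC\big)^{1/2}\ll LH^{3/2}\sqrt{\frac MC}+\frac{LMH}C+L\sqrt{HMK}+\frac{\sqrt K\,ML}C .$$
Inserting $H\preccurlyeq\langle t\rangle C/L$ finishes the proof. ∎

## 4. A spectral lemma

A *Möbius sequence* is one of the form $b_l=\mu(l)l^{it}\mathbf 1_{l\in I,\,(l,j)=1}$, where $I$ is an interval on which $l\asymp L$. For any sequence $b$, put $\beta(x)=\sum_lb_le(lx)$ and
$$G_{h,\alpha}(y)=\beta\Big(\frac{\bar\alpha-1/y}h\Big)\,\overline{\beta\Big(\frac{y-\alpha}h\Big)},\qquad\alpha\bar\alpha\equiv1\pmod h .$$
For $\chi\bmod q$, $v\in\mathbb R$, $H\gg1$ and a bump $\Psi$ on $(0,\infty)^2$, define
$$\mathcal K(q,\chi,v)=\sum_{h\ge1,\ q\mid h}\frac1h\ \sideset{}{^*}\sum_{\alpha\bmod h}\bar\chi(\alpha)\int_0^\infty G_{h,\alpha}(y)\,\Psi(h/H,y)\,y^{iv}\,dy .$$

**Lemma 7.** *For a Möbius sequence $b$,*
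$$\mathcal K(q,\chi,v)\preccurlyeq\min\Big\{\frac{HL}q,\ L^{2\Theta}\Big(1+\frac HL\Big)^{1/2}\Big\}.$$

*Proof.* We have
$$\sum_{\alpha\bmod h}\int_{y\asymp1}|\beta((y-\alpha)/h)|^2dy\ll h\int_0^1|\beta|^2\ll hL,$$
and similarly for the other factor of $G_{h,\alpha}$. Cauchy–Schwarz gives the first bound. For the second, we express $\mathcal K$ through inner products of Poincaré series.

**Step 1: Poincaré series.** On the open subset of $\mathrm{SL}_2(\mathbb R)$ where the lower right entry is positive, use the coordinates
$$g=n(x)\begin{pmatrix}1/d&0\\c&d\end{pmatrix},\qquad n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}.$$
Haar measure is $dx\,dc\,dd$. Let $\Gamma=\Gamma_0(q)$ and $\Gamma_\infty=n(\mathbb Z)$. Let $\chi(\gamma)$ denote $\chi$ of the lower right entry of $\gamma$, and put $\mathcal L=L^2(\Gamma\backslash \mathrm{SL}_2(\mathbb R),\chi)$.

For a bump $\psi$ on $\mathbb R\times(0,\infty)$ and any $l\ge1$, put $\lambda=l/L$ and
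$$f_l(g)=\frac{e(lx)}{\sqrt{H\lambda}}\Big(\frac d{\sqrt l}\Big)^{iv}\psi\Big(\frac{c}{H\sqrt\lambda},\frac d{\sqrt\lambda}\Big),\qquad P_{l,\psi}(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\bar\chi(\gamma)f_l(\gamma g).$$
We extend $f_l$ by zero. Then $P_{l,\psi}\in\mathcal L$ is smooth and compactly supported modulo $\Gamma$. If $\chi$ is principal, it is orthogonal to the constants.

Suppose $\gamma$ has bottom row $(h,\alpha)$ with $h\ne0$, and put $y=hx+\alpha$. Then $\gamma g$ has $x$-coordinate $(\bar\alpha-1/y)/h$ modulo $1$, and bottom row $(h/d+yc,\,yd)$. Unfolding therefore gives
$$\langle P_{l_1,\psi_1},P_{l_2,\psi_2}\rangle=\mathbf 1_{l_1=l_2}\iint\psi_1\bar\psi_2+\sum_{\substack{h\ne0\\q\mid h}}\frac1{|h|}\sideset{}{^*}\sum_{\alpha\bmod h}\bar\chi(\alpha)\int_0^\infty e\Big(l_1\frac{\bar\alpha-1/y}h-l_2\frac{y-\alpha}h\Big)\Phi\Big(\frac hH,y\Big)y^{iv}dy.\tag{6}$$
Here $\lambda_i=l_i/L$ and, after rescaling $c$ by $H$,
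$$\Phi(\xi,y)=\frac{(l_2/l_1)^{iv/2}}{\sqrt{\lambda_1\lambda_2}}\iint\psi_1(p_1)\overline{\psi_2(p_2)}\,dc\,dd,\qquad p_1=\frac{(\xi/d+yc,\ yd)}{\sqrt{\lambda_1}},\quad p_2=\frac{(c,d)}{\sqrt{\lambda_2}}.$$

Take $l_1=l_2=u$. Then $\Phi\preccurlyeq1$, and $\Phi$ is supported where $y\asymp1$ and $|h|\ll Hu/L$. By (3),
$$\|P_{u,\psi}\|^2\preccurlyeq1+\sum_{\substack{0<h\ll Hu/L\\ q\mid h}}\frac{(uhq)^{1/2}}h\ll u\Big(1+\frac HL\Big)^{1/2}.\tag{7}$$

**Step 2: Hecke operators.** For $(m,q)=1$, let
$$T_mF(g)=m^{-1/2}\sum_{ad=m}\chi(a)\sum_{b\bmod d}F\Big(m^{-1/2}\begin{pmatrix}a&b\\0&d\end{pmatrix}g\Big).$$
Put $D_m=\operatorname{diag}(m^{1/2},m^{-1/2})$ and $W_lF(g)=\int_0^1F(n(x)g)e(-lx)\,dx$.

If $(m,u)=1$, only $a=1$ contributes to $W_uT_mF$. Hence $W_uT_mF(g)=m^{1/2}W_{um}F(D_m^{-1}g)$. Also $f_{um}(g)=m^{-1/2}f_u(D_mg)$. Unfolding gives $\langle T_mF,P_{u,\psi}\rangle=\langle F,P_{um,\psi}\rangle$, that is,
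$$P_{um,\psi}=T_m^*P_{u,\psi}\qquad\text{if }(m,uq)=1.$$

Each squarefree $l$ is uniquely $um$ with $u\mid q$ and $(m,q)=1$. Hence
$$\sum_lb_lP_{l,\psi}=\sum_{u\mid q}\mathcal T_uP_{u,\psi},\qquad\mathcal T_u=\sum_{(m,q)=1}b_{um}T_m^* .$$

We use the spectral decomposition of $\mathcal L$ (see [GJ]) in the following qualitative form. On the orthogonal complement of the constants, the $T_m$ and the Casimir operator $\mathscr C$ are simultaneously unitarily equivalent to multiplication operators. The eigenvalue systems which occur are those of cuspidal newforms of level dividing $q$ and those of unitary Eisenstein series, as in Lemma 5(b).

By that lemma, the multiplier of $\mathcal T_u$ at $F$ is $\preccurlyeq\nu_F^\varepsilon(L/u)^\Theta$. Splitting the spectrum at $\nu_F=X^{2A}$ gives, for each fixed $A$,
$$\|\mathcal T_uP_{u,\psi}\|\preccurlyeq(L/u)^\Theta\big(\|P_{u,\psi}\|+X^{-A}\|\mathscr CP_{u,\psi}\|\big).$$
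The function $\mathscr CP_{u,\psi}$ is the Poincaré series of $\mathscr Cf_u$, so its norm is $X^{O(1)}$. By (7) and $\Theta\ge\frac12$, we conclude that
$$\Big\|\sum_lb_lP_{l,\psi}\Big\|\preccurlyeq L^\Theta(1+H/L)^{1/4}.\tag{8}$$

**Step 3: recovering $\mathcal K$.** Extend $\Psi$ by zero to $\xi\le0$. Fix a bump $\theta$ on $\mathbb R\times(0,\infty)$ with integral $1$, and a bump $U_1$ equal to $1$ on $I/L$. The map
$$(\xi,y,c,d,\lambda_1,\lambda_2)\mapsto(p_1,p_2,\lambda_1,\lambda_2)$$
is a fixed diffeomorphism of $(\mathbb R\times(0,\infty))^2\times(0,\infty)^2$. Therefore
$$\sqrt{\lambda_1\lambda_2}\,U_1(\lambda_1)U_1(\lambda_2)\,\Psi(\xi,y)\,\theta(c,d)$$
is a bump in $(p_1,p_2,\lambda_1,\lambda_2)$. Separating variables writes it as a superposition, of total mass $\preccurlyeq1$, of products $\psi_1(p_1)\overline{\psi_2(p_2)}\lambda_1^{is_1}\lambda_2^{is_2}$.

Divide by $\sqrt{\lambda_1\lambda_2}$, integrate over $c$ and $d$, and compare with (6). This shows that $\mathcal K$ is the same superposition of expressions
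$$\Big\langle\sum_lb'_lP_{l,\psi_1},\ \sum_lb''_lP_{l,\psi_2}\Big\rangle+O(X^\varepsilon L).$$
The error comes from the diagonal term in (6). The sequences $b'$ and $b''$ are $b$ multiplied by imaginary powers of $l$, so they are Möbius sequences up to unimodular constants. Cauchy–Schwarz and (8) give the second bound. ∎

## 5. Bilinear sums

**Proposition 8.** *Let $a_m\preccurlyeq1$ be arbitrary, and put $R=1+C/\sqrt{ML}$.*

(a) *If $b$ is a Möbius sequence, then*
$$\mathcal B\preccurlyeq R^{1/2}ML^\Theta+RL\sqrt{MC}+ML/C.$$

(b) *If $L=1$ and $b_l=\mathbf 1_{l=1}$, then*
$$\mathcal B\preccurlyeq\sqrt{RM(M+C)}.$$

*Proof.* In case (b) we have $\mathcal B=\mathcal B'$, so in both cases it suffices to treat $\mathcal B'$. Choose an even Schwartz function $V_0\ge0$, with $\widehat V_0$ compactly supported, such that $V_0(m/M)\ge1$ on the support of $a$. By Cauchy–Schwarz, $|\mathcal B'|^2\preccurlyeq M\Sigma$, where
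$$\Sigma=\sum_{m\in\mathbb Z}V_0\Big(\frac mM\Big)\Big|\sum_c\frac{w(c)}c\sideset{}{^*}\sum_{a\bmod c}e\Big(\frac{ma}c\Big)\beta\Big(\frac{\bar a}c\Big)\Big|^2 .$$
Poisson summation gives
$$\Sigma=M\sum_{c_1,c_2}\frac{\overline{w(c_1)}w(c_2)}{c_1c_2}\sideset{}{^*}\sum_{a_1\bmod c_1}\ \sum_{\substack{a_2\in\mathbb Z\\(a_2,c_2)=1}}\widehat V_0\Big(\frac{Mh}{c_1c_2}\Big)\overline{\beta\Big(\frac{\bar a_1}{c_1}\Big)}\beta\Big(\frac{\bar a_2}{c_2}\Big),$$
where $h=a_1c_2-a_2c_1$.

If $h=0$, then $(a_1,c_1)=(a_2,c_2)$. By the additive large sieve, these terms contribute
$$\ll ML+ML^2/C^2.\tag{9}$$
The terms with $h<0$ give the complex conjugate of those with $h>0$. Call the latter $\Sigma_+$.

**Step 1: switching to the modulus $h$.** Complete the column $(a_1,c_1)^{\mathsf T}$ to a matrix $\gamma_1\in \mathrm{SL}_2(\mathbb Z)$ with bottom row $(c_1,d_1)$. Then
$$\binom{a_2}{c_2}=\gamma_1\binom{\alpha}{h}$$
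defines a bijection between primitive vectors, and $c_2=\alpha c_1+hd_1$.

The matrix $\gamma_1\left(\begin{smallmatrix}\alpha&*\\h&\bar\alpha\end{smallmatrix}\right)$ has bottom row $(c_2,d_2)$, where $d_2\equiv\bar a_2\pmod{c_2}$ and $c_1=\bar\alpha c_2-hd_2$. With $y=c_2/c_1$, we get
$$\frac{\bar a_1}{c_1}\equiv\frac{y-\alpha}h,\qquad\frac{\bar a_2}{c_2}\equiv\frac{\bar\alpha-1/y}h\pmod1 .$$

The summand is invariant under $(d_1,\alpha)\mapsto(d_1+c_1,\alpha-h)$. We may therefore let $\alpha$ run modulo $h$ and let $d_1$ run over all integers coprime to $c_1$. Remove this coprimality by Möbius inversion, dividing $c_1,d_1,c_2$ by $g$. The sum over $d_1$ then becomes a sum over $c_2\equiv\alpha c_1 \pmod h$, and we obtain the exact formula
$$\Sigma_+=M\sum_g\mu(g)\sum_{h\ge1}\ \sideset{}{^*}\sum_{\alpha\bmod h}\ \sum_{c_2\equiv\alpha c_1\,(h)}\frac{\overline{w(gc_1)}w(gc_2)}{g^2c_1c_2}\,\widehat V_0\Big(\frac{Mh}{g^2c_1c_2}\Big)G_{h,\alpha}\Big(\frac{c_2}{c_1}\Big).$$

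**Step 2: separating $c_1$ from $c_2$.** Use a smooth dyadic partition to localise $h\asymp H$, where $1\ll H\ll C^2/M$. Separate variables in $\widehat V_0$. This leaves a factor $M/C^2$, a bump $U(h/H)$, and coefficients $|w_i(c_i)|\le1$ supported on $c_i\sim C/g$.

Take a bump $U_1$ equal to $1$ on $[\frac12,2]$, and insert the identities
$$G_{h,\alpha}\Big(\frac{c_2}{c_1}\Big)=\frac1{2\pi}\int\Big(\frac{c_1}{c_2}\Big)^{iv}\int_0^\infty G_{h,\alpha}(y)U_1(y)y^{iv}\,\frac{dy}y\,dv,$$
$$\mathbf 1_{c_2\equiv\alpha c_1\,(h)}=\frac1h\sum_{q\mid h}\ \sideset{}{^*}\sum_{u\bmod q}e\Big(\frac{u(c_2-\alpha c_1)}q\Big).$$
By integration by parts in $y$, we may restrict to $|v|\le Z:=X^\varepsilon(1+L/H)$.

Put
$$E_1(u)=\sum_cw_1(c)c^{iv}e(-uc/q),\qquad E_2(u)=\sum_cw_2(c)c^{-iv}e(uc/q),$$
and let $\|\cdot\|_q$ be the $\ell^2$-norm on $(\mathbb Z/q\mathbb Z)^\times$. Expand $E_1$ and $E_2$ in multiplicative characters. Parseval's identity and Cauchy–Schwarz give
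$$\sideset{}{^*}\sum_{u\bmod q}E_1(\alpha u)E_2(u)=\sum_{\chi\bmod q}\kappa_\chi\bar\chi(\alpha),\qquad\sum_\chi|\kappa_\chi|\le\|E_1\|_q\|E_2\|_q .$$
The coefficients $\kappa_\chi$ do not depend on $h$. With $\Psi(\xi,y)=U(\xi)U_1(y)/y$, it therefore suffices to bound
$$\frac M{C^2}\sum_{g\le2C}\int_{-Z}^Z\sum_{q\ll H}\|E_1\|_q\|E_2\|_q\max_{\chi\bmod q}|\mathcal K(q,\chi,v)|\,dv.\tag{10}$$

**Step 3: proof of (a).** By (2) and Lemma 7, the part $q\sim S\ll H$ of (10) is
$$\preccurlyeq M\Big(1+\frac{S^2Z}C\Big)\min\Big\{\frac{HL}S,\,L^{2\Theta}\Big(1+\frac HL\Big)^{1/2}\Big\}\preccurlyeq ML^{2\Theta}\Big(1+\frac HL\Big)^{1/2}+\frac{MHL(H+L)}C .$$
Since $MH\ll C^2$ and $1+H/L\ll R^2$, this is $\ll RML^{2\Theta}+R^2L^2C$. Together with (9), this proves (a).

**Step 4: proof of (b).** Now $Z\preccurlyeq1$, and orthogonality gives $\|E_i\|_q^2\ll(q+C/g)C/g$. Also
$$\mathcal K(q,\chi,v)\preccurlyeq\sum_{h\asymp H,\ q\mid h}|S_\chi(1,1;h)|/h .$$
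Let $h_2$ be the squarefull part of $h$. Twisted multiplicativity and the second bound in (3) give $S_\chi(1,1;h)\preccurlyeq(hh_2)^{1/2}$.

The sum of $h_2^{-1/2}$ over squarefull $h_2\ll H$ is $\preccurlyeq1$. Hence $\sum_q\max_\chi|\mathcal K|\preccurlyeq H^{1/2}$, and (10) is
$$\preccurlyeq M(1+H/C)H^{1/2}\ll R(M+C).$$
Together with (9), this proves (b). ∎

## 6. Proof of Theorem 4

The bound is trivial if $|t|>X$, so assume $|t|\le X$. Remove the absolute values by introducing coefficients $|w(c)|\le1$. Put $B=X^\eta$, and note that
$$B\le X^{1/10},\qquad T\ll X^{1/10},\qquad CT=R\sqrt X .$$
Apart from the factor $(1+|t|/T)^{3/2}$, the target is $RX/B$.

If $R\ge B^2$, Proposition 8(b) gives the bound $\preccurlyeq X\sqrt R+RX^{3/4}\ll RX/B$. So assume $R<B^2$, and put
$$z=\frac X{CB^2},\qquad\text{so that}\quad X^{1/10}\ll z\ll X^{3/5}.$$

**The decomposition.** Write $\Lambda(n)=\sum_{km=n}\mu(m)\log k$. Localise $k\asymp K$ by a smooth dyadic partition. We keep the pieces with $K\ge BT$ as they are.

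If $K<BT$, then $m\gg X^{4/5}$, so $m>z$. Let $\mu_z=\mu\mathbf 1_{[1,z]}$ and $E=\mathbf 1_{\{1\}}-\mu_z*1$. Then $\mu*E=\mu-\mu_z$, and $E$ vanishes on $[1,z]$. Fix a smooth function $\omega$ equal to $0$ on $(0,\frac12]$ and to $1$ on $[1,\infty)$. For $m>z$ we obtain
$$\mu(m)=-\sum_{\substack{m_1dl=m\\ d\le z}}\mu(m_1)\mu(d)\,\omega(dl/z).$$
Localise $l\asymp L$ smoothly, and split the Möbius variables into dyadic intervals, with $d\sim D$. Only pieces with $D\le z\ll DL$ occur.

In all pieces, separate variables in $V$ and $\omega$. This changes $t$ by at most $X^\varepsilon$ in each variable. There are $\preccurlyeq1$ pieces, and they fall into two cases.

**Case 1: $K\ge BT$, or $K<BT\le L$.** We apply Proposition 6. In the first alternative the smooth variable is $k$, and (5) holds with parameter $1$. In the second it is $l$, and (5) holds with parameter $\max(1,K)\ll X^{1/5}$.

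To verify (5), note that $a$ is a convolution of at most three sequences. Write each of their variables as $u_in_i$, with $u_i\mid g^\infty$ and $(n_i,g)=1$. There are $\preccurlyeq1$ choices of the $u_i$, and $g\mid\prod u_i$. By Lemma 5(a) and partial summation, each sum over $n_i$ is $\preccurlyeq$ the square root of its length. The only exception is the $k$-variable with a principal character, where the trivial bound loses $O(\sqrt K)$. This proves (5).

The smooth variable has length at least $BT$, and $\langle t\rangle\le T(1+|t|/T)$. So Proposition 6 bounds the piece by $X^\varepsilon(1+|t|/T)^{3/2}$ times
$$\frac{T^{3/2}C\sqrt X}{BT}+\frac{TX}{BT}+\sqrt{X^{1/5}\,TCX}+\frac{X^{11/10}}C\ll\frac{RX}B+\sqrt R\,X^{17/20}\ll\frac{RX}B .$$

**Case 2: $K,L<BT$.** Then
$$z\ge D\gg\frac z{BT}=\frac{\sqrt X}{RB^3}\ge\frac{X^{1/5}}R .$$
Apply Proposition 8(a), with the Möbius sequence in the variable $d$. Since $1-\Theta=5\eta\le\frac12$, the piece is
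$$\preccurlyeq R^{1/2}XD^{-5\eta}+R\sqrt{XDC}+\frac XC\ll R^{1/2+5\eta}\frac XB+\frac{RX}B\ll\frac{RX}B .$$
This proves Theorem 4. ∎

## 7. The one-level density

### 7.1 Explicit formula and trace formula

The explicit formula ([CDFMS, Lemma 2.1], [ILS, §4]) holds for any compact support. It gives
$$\mathcal D_N(\phi)=\widehat\phi(0)+\frac{\phi(0)}2-\frac{2\mathcal P_N}{\Omega_N\log N}+O\Big(\frac1{\log N}\Big),$$
where
$$\mathcal P_N=\sum_{(n,N)=1}\frac{\Lambda(n)}{\sqrt n}\,\widehat\phi\Big(\frac{\log n}{\log N}\Big)\sum_f\omega_f\lambda_f(n).$$
Also $\Omega_N\asymp1$ for large $N$ (see [CDFMS, §2] and [ILS, §2]). So (1) holds whenever $\mathcal P_N\ll1$.

For $n>1$ coprime to $N$, the Kuznetsov formula [CDFMS, Lemma 2.3] or the Petersson formula gives
$$\sum_f\omega_f\lambda_f(n)=\sum_{N\mid c}\frac{S(n,1;c)}c\,\mathcal J\Big(\frac{4\pi\sqrt n}c\Big)-\mathrm{Old}(n)-\mathrm{Eis}(n).\tag{11}$$
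For (H), we have $\mathcal J=2\pi i^{-k}J_{k-1}$ and $\mathrm{Eis}=0$. For (M), with $\zeta_N(s)=(1-N^{-s})\zeta(s)$,
$$\mathcal J(x)=\frac{2i}\pi\int_{\mathbb R}\frac{r\,\mathfrak h(r)J_{2ir}(x)}{\cosh\pi r}dr,\qquad \mathrm{Eis}(n)=\frac{N+1}{\pi N^2}\int_{\mathbb R}\frac{\mathfrak h(r)\sum_{ab=n}(a/b)^{ir}}{\zeta_N(1+2ir)\zeta_N(1-2ir)}dr .$$

The oldform term is $\mathrm{Old}(n)=\sum_F\kappa_F\lambda_F(n)$, summed over eigenforms of level one. The normalised inner product of $F(z)$ and $F(Nz)$ is $\lambda_F(N)\sqrt N/(N+1)$; see [ILS, §2], whose computation applies equally to Maass forms. If $\omega_F$ denotes the weight at level one, Gram–Schmidt and the Kim–Sarnak bound give
$$\kappa_F=\frac{\omega_F}{N+1}\Big(1-\frac{N\lambda_F(N)^2}{(N+1)^2}\Big)^{-1},\qquad\sum_F|\kappa_F|\,\nu_F^\varepsilon\ll\frac1N\tag{12}$$
for small $\varepsilon$.

Fix a bump $U$ with $\sum_{Y\in2^{\mathbb Z}}U(x/Y)=1$.

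**Lemma 9.** *We have $\mathcal J(x)U(x/Y)=\int\rho_Y(t)x^{-it}dt$, where*
$$\rho_Y(t)\ll\min\{\langle t\rangle^{-1},\ (Y+Y^8)\langle t\rangle^{-9}\}.$$
*In particular, $\mathcal J(x)\ll x$ for all $x>0$, and $\mathcal J'(x)\ll1$ for $x\le4\pi$.*

*Proof.* For $\Re\nu\ge1$,
$$J_\nu(x)=\frac1{2\pi i}\int_{(-1/2)}m_\nu(s)x^{-s}ds,\qquad m_\nu(s)=2^{s-1}\frac{\Gamma(\frac{\nu+s}2)}{\Gamma(1+\frac{\nu-s}2)}.$$
In case (M), move the $r$-contour to $\Im r=-5$. This is justified by the bound $J_\nu(x)\ll x^{\Re\nu}/|\Gamma(\nu+\frac12)|$. It writes $\mathcal J$ as a linear combination of $J_1,J_3,\dots,J_9$, plus
$$\int_{\mathbb R} g(r)\frac{J_{10+2ir}(x)}{\cosh\pi r}\,dr\qquad\text{with }g\in L^1(\mathbb R).$$

For $s=\sigma+2i\tau$ with $-8\le\sigma\le0$, Stirling's formula gives
$$\frac{m_{10+2ir}(s)}{\cosh\pi r}\ll\langle r+\tau\rangle^{\frac{\sigma+9}2}\langle r-\tau\rangle^{\frac{\sigma-11}2}e^{\frac\pi2(|r-\tau|-|r+\tau|)-\pi|r|}\ll\langle\tau\rangle^{\sigma-1},$$
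uniformly in $r$. Indeed, if $r\tau\le0$, then $|r+\tau|\le|r-\tau|=|r|+|\tau|$ and the exponential is at most $1$. Otherwise the exponential is at most $e^{-\pi|r|}$, which absorbs all powers of $\langle r\rangle$.

So in both families $\mathcal J(x)=\frac1{2\pi i}\int_{(-1/2)}m(s)x^{-s}ds$. In the strip $-8\le\Re s\le0$, the function $m$ has at most simple poles at $-1,-3,-5,-7$, and away from them $m(s)\ll\langle\Im s\rangle^{\Re s-1}$. If $\widetilde U$ is the Mellin transform of $U$, then
$$\rho_Y(t)=\frac1{4\pi^2i}\int_{(-1/2)}m(s)Y^{it-s}\widetilde U(it-s)\,ds .$$
Moving the contour to $\Re s=0$ gives the first bound, and moving it to $\Re s=-8$ gives the second. ∎

### 7.2 Terms that need only (D)

Suppose $\operatorname{supp}\widehat\phi\subset[-\frac52,\frac52]$.

In $\mathrm{Eis}(p)$, move the contour for the term $p^{\pm ir}$ to $\Im r=\pm\frac15$. By (D) we cross no poles, and $\mathrm{Eis}(p)\ll N^{-1}p^{-1/5}$. We bound higher prime powers trivially. The Eisenstein part of $\mathcal P_N$ is then $O(N^{-1/4})$.

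By Weil's bound and $\mathcal J(x)\ll x$, a pair $(n,c)$ contributes $O(\Lambda(n)c^{-3/2+\varepsilon})$ to the Kloosterman part of $\mathcal P_N$. At a total cost of $O(N^{-1/3})$, we may therefore discard the terms with $n\ll N$ or $c\gg N^6$, and drop the condition $(n,N)=1$.

### 7.3 Proof of Theorem 1

Choose $\sigma<10/(3+2\Theta)$ with $\operatorname{supp}\widehat\phi\subset[-\sigma,\sigma]$. Since $\frac12-\eta=(3+2\Theta)/10$, we have $\sigma(\frac12-\eta)<1$. We show that for some $\delta>0$,
$$\sum_{N\sim Q,\ N\text{ prime}}|\mathcal P_N|\ll Q^{1-\delta}.\tag{13}$$

By (12) and Lemma 5(c), the oldforms contribute $O(N^{\sigma(\Theta-1/2)-1+\varepsilon})$ to $\mathcal P_N$. This is a negative power of $N$, because $\Theta-\frac12\le\frac12-\eta$.

In the Kloosterman part, insert $U(n/X)\,U(4\pi\sqrt n/(cY))$ for dyadic $X$ and $Y$. Then $c\asymp C:=\sqrt X/Y$. By §7.2, only $O(\log^2Q)$ pieces remain. They satisfy
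$$Q\ll X\ll Q^\sigma,\qquad Q\ll C\ll Q^6,$$
so $X^{2/5}\ll C\ll X^6$.

In each piece, apply Lemma 9 together with the formula
$$\widehat\phi\Big(\frac{\log n}{\log N}\Big)=\frac{\log N}{2\pi}\int\phi\Big(\frac{r\log N}{2\pi}\Big)n^{-ir}dr .$$
The density in this formula is $O(\langle r\rangle^{-3}\log Q)$, uniformly for $N\sim Q$.

Now take absolute values for each $c$. Each $c$ has $O(1)$ prime factors $N\sim Q$. Theorem 4, with $R\asymp1+1/Y$ and $T\asymp1+Y$, bounds the contribution of the piece to (13) by
$$X^{1/2-\eta+\varepsilon}\Big(1+\frac1Y\Big)\int|\rho_Y(t)|\Big(1+\frac{|t|}{1+Y}\Big)^{3/2}dt\ll X^{1/2-\eta+2\varepsilon}\ll Q^{\sigma(1/2-\eta)+5\varepsilon}.$$
This proves (13).

Hence $|\mathcal P_N|\le1$ for all but $O(Q^{1-\delta})$ primes $N\sim Q$. Summing over dyadic ranges proves the theorem. ∎

### 7.4 Proof of Corollary 2

Take $\phi=\psi^2$, where $\widehat\psi\in C_c^\infty(-\frac54,\frac54)$ is real, even, and close in $L^2$ to the indicator of that interval. Then $\phi\ge0$ on $\mathbb R$, and $\widehat\phi(0)/\phi(0)$ is as close to $\frac25$ as we wish. All $\gamma_f$ are real, so the average order of vanishing is at most $\mathcal D_N(\phi)/\phi(0)$. Theorem 1 gives the first claim.

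The root number of $f$ is $-i^k\sqrt N\lambda_f(N)$. Its weighted average is $O(N^{-1/2+\varepsilon})$, by Petersson's formula at $n=N$ and Weil's bound. (The oldforms contribute $O(1/N)$ to that formula, by the Gram–Schmidt computation above.) So each sign has weighted proportion $\frac12+o(1)$.

Let $\rho$ be the weighted proportion of forms of sign $+1$ with $L(\frac12,f)=0$. These vanish to order at least $2$, and forms of sign $-1$ vanish to order at least $1$. Therefore $\frac12+\rho\le\frac9{10}+\varepsilon+o(1)$, which gives the second claim. ∎

### 7.5 Proof of Theorem 3

For $(n,c)=1$ we have $S(n,1;c)=\varphi(c)^{-1}\sum_{\chi\bmod c}\tau(\bar\chi)^2\chi(n)$. Let $1\le y\le N^2$ and $N\le c\le N^6$. Then (D) gives
$$\sum_{n\le y}\Lambda(n)S(n,1;c)\ll\frac y{\varphi(c)}+c\sqrt y\log^2N\ll c\sqrt y\log^2N .$$

Consider the block $n\sim2^{-j}N^2$, where $j\ge1$. Since $\widehat\phi$ vanishes to infinite order at $2$, both $\widehat\phi$ and $\widehat\phi'$ are $O((j/\log N)^3)$ at $\log n/\log N$. By partial summation and Lemma 9, the Kloosterman part of the block is
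$$\ll\Big(\frac j{\log N}\Big)^3\sum_{c\le N^6,\ N\mid c}\frac{2^{-j/2}N\log^2N}c\ll j^32^{-j/2}.$$
The oldform part satisfies the same bound. This follows from (12), Cauchy–Schwarz and Iwaniec's estimate $\sum_{n\le y}|\lambda_F(n)|^2\ll\nu_F^\varepsilon y$ [Iw].

Summing over $j$ and using §7.2 gives $\mathcal P_N\ll1$. ∎
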